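# Soliton resolution and extinction rates for the critical fast diffusion equation in bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the extinction profile of every nonnegative solution of the Sobolev critical fast diffusion equation in a smooth bounded domain. We allow every dimension $n\ge3$, arbitrary energy, and a Brezis–Nirenberg term. The rescaled solution converges in relative error either to a steady state or to a sum of separated bubbles of comparable scales. In particular, there are no bubble towers. Outside a degenerate case, which is absent in star-shaped and in generic domains, the centres converge and the scales decay like $t^{-1/(n-2)}$ or $t^{-1/(n-1)}$. The second rate is new, and we show that it occurs.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be smooth, bounded and connected, and let $d(x)=\operatorname{dist}(x,\partial\Omega)$. Put
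$$p=\tfrac{n+2}{n-2},\qquad k=\tfrac{n-2}2,\qquad q=\tfrac4{n+2},\qquad L=-\Delta-b,\qquad 0\le b<\lambda_1(\Omega).$$
We consider bounded solutions $u\ge0$, $u\not\equiv0$, of
$$\partial_\tau u^p=-Lu\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$
Such a solution vanishes at a finite time $T^*$. The *rescaled solution* $v=(q(T^*-\tau))^{-k/2}u$, in the time $t=q^{-1}\log\frac{T^*}{T^*-\tau}$, solves
$$\partial_tv^p=-Lv+v^p\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega. \tag{1.2}$$

### Previous results

* Jin and Xiong [JX1, Theorem 1.1] proved that if $n\ge4$ and $b>0$, then there are a positive steady state $S$ and $c>0$ such that
$$\|v(t)/S-1\|_{C^2(\overline\Omega)}\le Ct^{-c}\qquad(t\ge1). \tag{1.3}$$
 For $b=0$ or $n=3$ they obtained a Struwe decomposition along subsequences of times.
* For $b=0$, Sire, Wei and Zheng [SWZ] constructed multi-bubble solutions with scales of order $t^{-1/(n-2)}$, the rate predicted by Galaktionov and King [GK]. They conjectured that bubble towers also exist.
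* For $b=0$, the best classification I know is that of Jin and Xiong [JX2]. They assume that the Sobolev quotient of the initial datum is at most $2^{2/n}$ times the Sobolev constant. Then either (1.3) holds, or $v$ is asymptotic to a single bubble with scale of order $t^{-1/(n-2)}$.

For the semilinear heat equation on $\mathbb R^N$, $N\ge7$, Kim and Merle [KM] classified multi-bubble dynamics under non-collision and nondegeneracy hypotheses. They found a second rate at degenerate configurations, and our second rate is its analogue. The preprint [Y] treats a Yamabe-type flow on closed manifolds. It mentions related gradient estimates for the Dirichlet problem in a 2026 work that I have not been able to consult.

### New results

Let $G$ be the Dirichlet Green function of $L$, and let $\mathbf Gg=\int_\Omega G(\cdot,y)g(y)\,dy$. Set
$$U_{a,\delta}(x)=(n(n-2))^{k/2}\Big(\frac{\delta}{\delta^2+|x-a|^2}\Big)^k,\qquad PU_{a,\delta}=\mathbf G(U_{a,\delta}^p).$$

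**Theorem 1.** *Let $n\ge3$ and $0\le b<\lambda_1$. Every rescaled solution satisfies exactly one of the following.*

*(i) It converges to a positive steady state, and (1.3) holds.*

*(ii) We have $b=0$ or $n=3$. There are $m\ge1$, $c>0$ and $C^1$ functions $a_i(t)\in\Omega$, $\delta_i(t)>0$, $1\le i\le m$, defined for large $t$, such that*
$$d(a_i)\ge c,\qquad |a_i-a_j|\ge c\ \ (i\ne j),\qquad \delta_i\ge c\,\delta_j,\qquad\delta_i\to0,$$
$$\Big\|\frac{v(t)}{\sum_iPU_{a_i(t),\delta_i(t)}}-1\Big\|_{L^\infty(\Omega)}\to0\quad\text{as }t\to\infty.$$

Thus towers, clusters and bubbles on top of a steady state never occur. This disproves the conjecture of [SWZ] in its setting of positive solutions.

From now on, $b=0$ or $n=3$. Let $\Gamma$ be the fundamental solution of $-\Delta$. Put $\Gamma_b=\Gamma$ if $b=0$, and $\Gamma_b(x)=\cos(\sqrt b|x|)/(4\pi|x|)$ if $n=3$. Then $H(x,y)=\Gamma_b(x-y)-G(x,y)$ is smooth on $\Omega\times\Omega$.

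Let $\mathcal C_m$ be the set of $m$-tuples of distinct points of $\Omega$. For $a\in\mathcal C_m$ define, as in [BLR], the matrix $M(a)$ by
$$M_{ii}=H(a_i,a_i),\qquad M_{ij}=-G(a_i,a_j)\quad(i\ne j).$$
By the Perron–Frobenius theorem, its least eigenvalue $\rho(a)$ is simple and has a positive unit eigenvector $e(a)$. Both are smooth in $a$.

Let $A=\int U_{0,1}^p$ and $V=\int U_{0,1}^{p+1}$. Let $\Lambda=\frac b{8\pi}\iint|x-y|U_{0,1}^5(x)U_{0,1}^5(y)$ if $n=3$, and $\Lambda=0$ otherwise. Put
$$c_*=\frac{n+1}{2pk^2V},\qquad c_1=2k^2A^2c_*,\qquad c_2=\Lambda c_*,\qquad c_3=A^2c_*,\qquad\alpha=\frac{c_1}{km},$$
$$\beta(a)=\frac{c_2}{km}\sum_ie_i^4,\qquad\gamma(a)=\alpha c_3\sum_ie_i^{2/k}|\nabla_{a_i}\rho|^2,\qquad Q_\pm(a)=\frac{\beta\pm\sqrt{\beta^2+4\gamma}}2.$$

**Theorem 2.** *In case (ii), the parameters can be chosen so that exactly one of the following holds.*

*(a) $a(t)\to a^\infty$ with $\rho(a^\infty)>0$, and $\delta_i^k\sqrt{2c_1t}\to\nu_i$. Here $\nu$ is the unique positive solution of $\nu_i(M(a^\infty)\nu)_i=1$, $1\le i\le m$.*

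*(b) $a(t)\to a^\infty$ with $\rho(a^\infty)=0<Q_+(a^\infty)$, and*
$$\delta_i(t)\,\big((n-1)Q_+(a^\infty)\,t\big)^{1/(n-1)}\to e_i(a^\infty)^{1/k}.$$

*(c) $b=0$, all limit points of $a(t)$ lie in $\Sigma_m=\{\rho=0,\ \nabla\rho=0\}$, and $t^{1/(n-1)}\delta_i\to\infty$.*

*For $b=0$, all the sets $\Sigma_m$ are empty if $\Omega$ is star-shaped. For any $\Omega$, they are empty for the parallel domain $\Omega_h$ at signed distance $h$, for almost every small $h$.*

In the original variables, $(T^*-\tau)^{-k/2}\|u(\tau)\|_\infty$ grows like $|\log(T^*-\tau)|^{1/2}$ in case (a). It grows like $|\log(T^*-\tau)|^{\frac{n-2}{2(n-1)}}$ in case (b). I do not know whether case (c) occurs, or whether the centres converge in that case.

**Theorem 3.** *Let $a^0\in\mathcal C_m$. If $\rho(a^0)>0$, there are solutions of type (a) with $a^\infty$ arbitrarily close to $a^0$. If $\rho(a^0)=0$ and $\nabla\rho(a^0)\ne0$, there are solutions of type (b) with $a^\infty$ arbitrarily close to $a^0$.*

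For $b=0$, the first assertion is due to [SWZ]. Theorem 3 has two consequences.

* Since $H(x,x)\to+\infty$ at $\partial\Omega$, we have $\rho>0$ when the $a_i$ are close to distinct boundary points. So for $n=3$, the conclusion of [JX1, Theorem 1.1] fails for every domain and every $b\in[0,\lambda_1)$.
* We have $\rho<0$ when two interior points are close, and $\mathcal C_m$ is connected. So for $b=0$ and $\Omega$ star-shaped, both rates occur for every $m\ge2$, and no other rate does.

**Method.** Moving spheres give a sup × inf inequality, in the spirit of Schoen's elliptic inequality (see [LZ]) and of Ye's work on the Yamabe flow [Ye]. It produces times at which all bubbles have comparable scales. A De Giorgi argument gives pointwise control of the kind developed in [DHR]. We then derive modulation equations whose errors are either of higher order or integrable in time. As in [Br, JX1], bubble interactions lower the energy, and this traps the solution.

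## 2. Preliminaries

For a positive function $v$ set
$$f=v^{-p}Lv-1,\qquad D=\int_\Omega f^2v^{p+1},$$
$$F=\int_\Omega\Big(|\nabla v|^2-bv^2-\tfrac{n-2}nv^{p+1}\Big)=\int_\Omega\big(f+\tfrac2n\big)v^{p+1}.$$
Let $F_m=2mV/n$. Before extinction, solutions are positive in $\Omega$ and classical up to the boundary [DKV, JX0]. They obey the comparison principle, as one sees by testing Kato's inequality with the first eigenfunction. Along (1.2),
$$\partial_tv^p=-fv^p,\qquad F'=-\tfrac2pD.$$

We quote the following facts about a rescaled solution. The first three are proved in [JX1] for all $n\ge3$ and $0\le b<\lambda_1$.

**(F1)** [JX1, Lemma 2.1, Corollary 2.7]. We have $C^{-1}\le\int v^{p+1}\le C$ and $\|f(t)\|_\infty\to0$. In particular, $F$ decreases to a finite limit $F_\infty$, and $\int_1^\infty D\,dt<\infty$.

**(F2)** [JX1, Proposition 3.2]. There are $d_0,C_0>0$ such that $v(x,t)\le C_0$ when $d(x)<d_0$ and $t\ge1$.

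**(F3)** [JX1, Proposition 3.3]. Every sequence $t_j\to\infty$ has a subsequence along which
$$v=v_\infty+\sum_{i=1}^mU_{a_i,\delta_i}+o(1)\quad\text{in }L^{p+1}.$$
Here $v_\infty\ge0$ is a steady state, $m\ge0$, $d(a_i)\ge d_0/2$, $\delta_i\to0$ and $F_\infty=F(v_\infty)+F_m$. Moreover, $\frac{\delta_i}{\delta_{i'}}+\frac{\delta_{i'}}{\delta_i}+\frac{|a_i-a_{i'}|^2}{\delta_i\delta_{i'}}\to\infty$ for $i\ne i'$.

**(F4)** [FS, Proposition 6.1]; for $n=3$ see also [Si]. If $S$ is a positive steady state, there is $\vartheta\in(0,\frac12)$ such that $|F(w)-F(S)|^{1-\vartheta}\le C\|Lw-w^p\|_2$ for $w$ near $S$ in $W^{2,2n}\cap H_0^1$.

**(F5)** If $v$ is bounded for $t\ge1$ and $\|v-S\|_{p+1}$ decays polynomially, then (1.3) holds. This is the regularity and interpolation argument of [JX1, Theorem 5.5 and proof of Theorem 1.1], which uses only these two hypotheses.

We also use standard bounds on the Green function:

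* $0<G\le C\Gamma$ and $\mathbf G1\le Cd$.
* For $y$ in a compact subset of $\Omega$: $G(x,y)\ge c\,d(x)$ and $|G(x,y)-\Gamma(x-y)|\le C$.
* For $x,y$ in a compact subset of $\Omega$: $G(x,y)\ge c\,\Gamma(x-y)$.

Finally, we use the following elementary fact repeatedly.

**(B)** Let $Y$ be locally Lipschitz on $[t_1,t_2)$, and let $0\le g\in L^1$. If $Y'\le g$ a.e. on $\{Y>Y_0\}$, then $Y\le\max\{Y_0,Y(t_1)\}+\int g$. If $t_2=\infty$ and $Y'\le g-\lambda(t)$ on that set, with $\lambda\ge0$ and $\int\lambda=\infty$, then $\limsup Y\le Y_0$.

**Lemma 2.1.** *Given $N,\theta>0$, there is $\eta>0$ with the following property. If $w,\sigma\in H_0^1(\Omega)$ are nonnegative, $Lw\le Nw^p$, $L\sigma\ge0$ and $\|(w-\sigma)_+\|_{p+1}\le\eta$, then $w\le(1+\theta)\sigma$.*

*Proof.* Let $Y(h)=\int(w-h\sigma)_+^{p+1}$, and let $1\le h'<h$. Test $L(w-h\sigma)\le Nw^p$ with $(w-h\sigma)_+$. On $\{w>h\sigma\}$ we have $w-h'\sigma\ge(1-h'/h)w$. The Sobolev inequality therefore gives
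$$Y(h)^{2/(p+1)}\le CN\int_{\{w>h\sigma\}}w^{p+1}\le CN\Big(\frac h{h-h'}\Big)^{p+1}Y(h').$$
Hence $Y_j=Y(1+\theta-2^{-j}\theta)$ satisfies $Y_{j+1}\le C_{N,\theta}^{\,j+1}Y_j^{(p+1)/2}$. Since $(p+1)/2>1$, we get $Y_j\to0$ when $Y_0$ is small. ∎

**Lemma 2.2.** *If $\liminf_{t\to\infty}\|v(t)\|_\infty<\infty$, then (i) holds.*

*Proof.* This is Simon's argument; for $b=0$ see also [JX2]. By (F1) and elliptic estimates, $v(t_j)\to S$ in $C^1$ along some sequence $t_j\to\infty$. Here $S$ is a positive steady state and $F(S)=F_\infty$.

Suppose $t$ is large and $\|v(t)-S\|_{p+1}\le\eta$, with $\eta$ small. Lemma 2.1, applied in both orders, shows that $v(t)/S$ is uniformly close to $1$. By elliptic estimates, (F4) then applies to $v(t)$. Thus $(F-F_\infty)^{1-\vartheta}\le C\sqrt D$, and
$$-\tfrac d{dt}(F-F_\infty)^\vartheta\ge c\sqrt D=c'\|\partial_tv^{(p+1)/2}\|_2 .$$
Integrating from $t_j$, with $j$ large, shows that $v$ never leaves this neighbourhood of $S$. In particular $v$ is bounded. The same two inequalities show that $F-F_\infty$ decays polynomially, and hence so does $\|v^{(p+1)/2}-S^{(p+1)/2}\|_2$. Now apply (F5). ∎

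**Lemma 2.3.** *Let $I(t)=\min_{\{d\ge d_0/4\}}v(t)$. There is $C$ such that for all $T\ge1$,*
$$\max_{\overline\Omega\times[1,T]}v\cdot\min_{[1,T]}I\le C.$$

*Proof.* Call the two factors $N$ and $I_*$, and let $R=d_0/4$. For $d(x)\ge d_0/2$, define on the annulus $\varrho\le|y-x|\le R$
$$\tilde v(y,t)=\Big(\frac\varrho{|y-x|}\Big)^{n-2}v\Big(x+\frac{\varrho^2(y-x)}{|y-x|^2},t\Big).$$
It satisfies $\partial_t\tilde v^p=\Delta\tilde v+b\varrho^4|y-x|^{-4}\tilde v+\tilde v^p$. Since $b\ge0$, it is a subsolution of (1.2).

There is $\varrho_0\le d_0/8$, independent of $x$ and $T$, such that $\tilde v\le v$ at $t=1$ whenever $\varrho\le\varrho_0$. Indeed, $|y-x|^kv(y,1)$ increases along rays in a ball $|y-x|\le\varrho_1$ of uniform radius, which gives the inequality there. Outside that ball, $\tilde v(y,1)\le C(\varrho/\varrho_1)^{n-2}\le I(1)$.

Take $\varrho=\min\{\varrho_0,R(I_*/N)^{1/(n-2)}\}$. For $1\le t\le T$ we have $\tilde v\le I_*\le v$ on the outer sphere, and $\tilde v=v$ on the inner sphere. Both functions are smooth and positive on the closed annulus. The maximum principle gives $\tilde v\le v$.

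Differentiating at the inner sphere gives $(y-x)\cdot\nabla v\ge-kv$ for $|y-x|=\varrho$. Varying $x$, we obtain $|\nabla\log v|\le k/\varrho$ on $\{d\ge3d_0/4\}\times[1,T]$.

If $N>C_0$, then $N$ is attained at a point with $d\ge d_0$. At that time $v\ge cN$ on a ball of radius $\varrho$. Hence (F1) gives
$$N\le C\varrho^{-k}\le C\max\{1,(N/I_*)^{1/2}\}.$$
Since $I_*\le I(1)$, the lemma follows. ∎

## 3. Modulation equations

Given parameters $(a_i,\delta_i)_{i\le m}$, write
$$U_i=U_{a_i,\delta_i},\quad\mu_i=\delta_i^k,\quad\delta=\max_i\delta_i,\quad r=\min\{1,\min_{i\ne j}|a_i-a_j|\},\quad s=\delta/r.$$
Let $\partial_{i0}=\delta_i\partial_{\delta_i}$ and $\partial_{il}=\delta_i\partial_{a_i^l}$ for $1\le l\le n$. Put $Z_{il}=\partial_{il}U_i$. Then $|Z_{il}|+|\partial_{il'}Z_{il}|\le CU_i$.

Write $\langle\cdot,\cdot\rangle_i$ and $\|\cdot\|_{(i)}$ for the inner product and norm of $L^2(\mathbb R^n,U_i^{p-1}dx)$. On this space let $T_i\phi=\Gamma*(U_i^{p-1}\phi)$. By stereographic projection, $T_i$ is unitarily equivalent to $\frac{n(n-2)}4\big(-\Delta_{\mathbb S^n}+\frac{n(n-2)}4\big)^{-1}$. Thus $T_i$ is compact and self-adjoint, and $T_iU_i=U_i$. The $Z_{il}$, $0\le l\le n$, form an orthogonal basis of $\ker(1-pT_i)$, and $p\|Z_{il}\|_{(i)}^2=1/(2c_*)$.

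We consider positive functions $v\in W^{2,2n}\cap H_0^1$ and parameters satisfying
$$d(a_i)>1/K,\quad\delta_i<K\delta_j,\quad s<\eta,\quad\|f\|_\infty<\tfrac12,\quad\Big\|v-\sum_iU_i\Big\|_{L^{p+1}(\Omega)}<\eta. \tag{3.1}$$
In this section, constants depend only on $n,b,\Omega,m,K$, and $\eta$ is small in terms of these. **No lower bound on $r$ is assumed.**

Let $\psi=v^p-\sum_jU_j^p$. Call the parameters *adapted* if $\int_\Omega\psi Z_{il}=0$ for all $i,l$. Since $\int U_j^pU_i\le Cs^{n-2}$ for $i\ne j$, we have
$$\Big(\partial_{jl'}\int_\Omega\psi Z_{il}\Big)=-\frac1{2c_*}\mathrm{Id}+O\Big(s^{n-2}+\sum_i\int_\Omega|\psi|U_i\Big). \tag{3.2}$$
By Hölder's inequality, the error tends to $0$ with $\eta$. The inverse function theorem therefore has two consequences.

* If the integrals $\int\psi Z_{il}$ are $o(1)$, the parameters can be made adapted by changing $\log\delta_i$ by $o(1)$ and $a_i$ by $o(\delta_i)$.
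* Adapted parameters are locally unique and depend continuously on $v$. Along (1.2) they continue as $C^1$ functions of $t$, as long as (3.1) holds.

**Lemma 3.1.** *Assume (3.1) and let $\sigma=\sum PU_i$. Then $c\delta^kd\le\sigma\le C\sum U_i$ and $|\sigma-\sum U_i|\le C\delta^k$. Moreover, $\|v/\sigma-1\|_\infty\to0$ uniformly as $\eta\to0$.*

*Proof.* Let $B_i^*=B(a_i,1/(2K))$ and $\tilde\sigma=\mathbf G(\sum U_i^p1_{B_i^*})$. Outside $B_i^*$ we have $U_i^p\le C\delta^{k+2}|y-a_i|^{-n-2}$. Together with $U_i=\Gamma*U_i^p$, the Green function bounds give the first assertions. They also give
$$0\le\sigma-\tilde\sigma\le C\delta^{k+2}d\le C\delta^2\tilde\sigma,\qquad\tilde\sigma\ge cU_i\ \text{ on }B_i^*.$$
Thus $0\le L\tilde\sigma\le C\tilde\sigma^p$ and $0\le Lv\le2v^p$, while $\|v-\tilde\sigma\|_{p+1}\to0$. Apply Lemma 2.1 in both orders. ∎

Define
$$\Phi=A^2\,\mu\cdot M(a)\mu+\Lambda\sum_i\delta_i^2,\qquad\mathcal E=D+\sqrt{s^{n-1}D}+s^{n-1/2}.$$

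**Proposition 3.2.** *Assume (3.1), with adapted parameters. Then*
$$\Big\|v-\sum_iU_i\Big\|_{p+1}^{p+1}\le C(D+s^{n-1}),\qquad F=F_m+\Phi+O(\mathcal E). \tag{3.3}$$
*Along (1.2), the velocities $\xi_{i0}=\delta_i'/\delta_i$ and $\xi_{il}=(a_i^l)'/\delta_i$ satisfy*
$$\xi_{il}=-c_*\partial_{il}\Phi+O(\mathcal E). \tag{3.4}$$

*Proof.* **Step 1: localization.** Let $\theta\in(0,\frac12)$ be a small number depending only on $n$. By Lemma 3.1, there is $\theta_1\in(0,1/(4K))$ such that, for small $\eta$,
$$|v-U_i|\le\theta U_i\quad\text{on }B_i:=B(a_i,\theta_1r).$$
Put
$$w_i=(v-U_i)1_{B_i},\qquad g_i=\big((1+f)v^p-U_i^p\big)1_{B_i},\qquad W=\sqrt D+\sum_i\|w_i\|_{(i)}.$$
Then
$$g_i=pU_i^{p-1}w_i+N_i+fv^p1_{B_i},\qquad|N_i|\le C_nU_i^{p-2}w_i^2\le C_n\theta U_i^{p-1}|w_i|. \tag{3.5}$$

Let $\kappa=s$ if $n=3$, and $\kappa=s^{n/2}|\log s|^{1/2}$ if $n\ge4$. In both cases $\kappa^2\le s^{n-1}$. Direct integration gives
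$$\delta^k\sup_{\mathbb R^n}\Gamma*(U_j^p1_{B_j^c})\le Cs^n,\qquad\delta^kr^{2-n}\|1_{B_j}\|_{(j)}\le C\kappa. \tag{3.6}$$
By the Cauchy–Schwarz inequality,
$$\delta^kr^{2-n}\int_{B_j}\big(|v^p-U_j^p|+|f|v^p\big)\le C\kappa W. \tag{3.7}$$
Outside $\bigcup B_j$ we have $v^p\le C\sum U_j^p$. Also $U_i\le C\delta^k\Gamma(\cdot-a_i)$. So (3.6) and (3.7) yield
$$\int_{\Omega\setminus B_i}\big(|\psi|+|f|v^p\big)U_i+\sum_{j\ne i}\int_{B_i}U_j^pU_i\le C(\kappa W+s^n). \tag{3.8}$$

**Step 2: an equation for $w_i$.** Define $h_i=(\varphi_i+\chi_i)1_{B_i}$, where
$$\varphi_i=A\Big(\sum_{j\ne i}\mu_jG(\cdot,a_j)-\mu_iH(\cdot,a_i)\Big),\qquad\chi_i=(\Gamma_b-\Gamma)*(U_i^p1_{B_i}).$$
We claim that
$$w_i=1_{B_i}\,\Gamma*g_i+h_i+\epsilon_i,\qquad\delta^k|\epsilon_i|\le C(\kappa W+s^n|\log s|)1_{B_i}. \tag{3.9}$$
To see this, subtract $U_i=\Gamma*U_i^p$ from $v=\mathbf G((1+f)v^p)$ at a point $x\in B_i$.

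* The sources outside the balls are controlled by (3.6).
* The terms $\mathbf Gg_j$, $j\ne i$, and $\mathbf Gg_i-\Gamma*g_i$ have kernels of size $O(r^{2-n})$. They are controlled by (3.7).
* What remains is $\chi_i+\sum_{j\ne i}\int_{B_j}G(x,\cdot)U_j^p-\int_{B_i}H(x,\cdot)U_i^p$.

Expand the last kernels at the centres of the balls. The linear terms vanish by symmetry, and the second derivatives are $O(r^{-n})$. This gives $\chi_i+\varphi_i+O(\delta^{k+2}r^{-n}|\log s|)$ and proves (3.9).

On $B_i$ we have $|\nabla^j\varphi_i|\le C\delta^kr^{2-n-j}$ for $j\le2$, and $|\chi_i|\le Cb\,\delta^k(\delta+|x-a_i|)$. By (3.6),
$$\|h_i\|_{(i)}\le C\kappa,\qquad\|\epsilon_i\|_{(i)}\le C\kappa s^{2-n}(\kappa W+s^n|\log s|)\le C(sW+s^{n/2}).$$

**Step 3: coercivity.** By (3.5) and (3.9),
$$(1-pT_i)w_i=-p1_{B_i^c}T_iw_i+1_{B_i}T_i\big(U_i^{1-p}(N_i+fv^p1_{B_i})\big)+h_i+\epsilon_i.$$
By scaling and compactness, the operator norm of $1_{B_i^c}T_i$ tends to $0$ with $s$. Adaptedness, (3.5) and (3.8) give
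$$|\langle w_i,Z_{il}\rangle_i|\le C_n\theta\|w_i\|_{(i)}+C(\kappa W+s^n).$$
On the orthogonal complement of its kernel, $1-pT_i$ has an inverse whose norm depends only on $n$. Choosing $\theta$ and then $\eta$ small, we obtain
$$W\le C\Big(\sqrt D+\sum_i\|h_i\|_{(i)}+s^{n/2}\Big)\le C(\sqrt D+\kappa). \tag{3.10}$$
Since $|w_i|^{p+1}\le U_i^{p-1}w_i^2$ and $\int_{B_i^c}U_i^{p+1}\le Cs^n$, the first estimate in (3.3) follows.

**Step 4: projections.** Let $\mathcal E_1=W^2+\kappa W+s^n|\log s|$. Take the inner product of (3.9) with $Z_{il}$ and with $U_i$. By (3.6) and (3.7), removing the factor $1_{B_i}$ in front of $\Gamma*g_i$ costs $O(\kappa W)$. Using $pT_iZ_{il}=Z_{il}$, $T_iU_i=U_i$ and (3.5), we get
$$\begin{aligned}\int_{B_i}fv^pZ_{il}&=-p\langle h_i,Z_{il}\rangle_i+O(\mathcal E_1),\\ (p-1)\langle w_i,U_i\rangle_i+\int_{B_i}fv^pU_i&=-\langle h_i,U_i\rangle_i+O(\mathcal E_1).\end{aligned} \tag{3.11}$$
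Up to errors $O(s^n|\log s|)$,
$$\begin{aligned}\langle h_i,U_i\rangle_i&=A\mu_i\varphi_i(a_i)-\Lambda\delta_i^2,\\ p\langle h_i,Z_{i0}\rangle_i&=kA\mu_i\varphi_i(a_i)-\Lambda\delta_i^2,\\ p\langle h_i,Z_{il}\rangle_i&=A\mu_i\delta_i\,\partial_{x_l}\varphi_i(a_i)\qquad(l\ge1).\end{aligned} \tag{3.12}$$
For the terms with $\varphi_i$, use Taylor's formula, $pU_i^{p-1}Z_{il}=\partial_{il}U_i^p$ and $\int U_i^p=A\mu_i$. The terms with $\chi_i$ occur only when $n=3$. For these, use that $\chi_i$ is radial about $a_i$ and that $\Gamma_b-\Gamma=-\frac b{8\pi}|x|+O(|x|^2)$. Then use the identity $\frac b{8\pi}\iint|x-y|U_i^5(x)U_i^5(y)=\Lambda\delta_i^2$ and its derivative in $\delta_i$.

Since $\varphi_i(a_i)=-A(M\mu)_i$, the right sides in the first line of (3.12) sum to $-\Phi$. The right sides in the other two lines equal $-\frac12\partial_{il}\Phi$.

We claim that $\mathcal E_1\le C\mathcal E$. For $n\ge4$ this follows from (3.10). Let $n=3$. Since $D\le C$ and $\int|f|v^pU_i\le C\sqrt D$, the identities for $Z_{i0}$ and (3.10) give $|\mu_i\varphi_i(a_i)|\le C(\sqrt D+s^2)$. Also $|h_i-\varphi_i(a_i)|\le C\delta^{1/2}r^{-2}(\delta+|x-a_i|)$ on $B_i$. Therefore
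$$\|h_i\|_{(i)}^2\le C\big(\delta\,\varphi_i(a_i)^2+s^3\big)\le C(D+s^3).$$
The first inequality in (3.10) now gives $W\le C(\sqrt D+s^{3/2})$, which proves the claim.

**Step 5: conclusion.** We have $\frac2n(p+1)=p-1$. Expanding $F=\int(f+\frac2n)v^{p+1}$ on each $B_i$ therefore gives
$$F=F_m+\sum_i\Big((p-1)\langle w_i,U_i\rangle_i+\int_{B_i}fv^pU_i\Big)+O(W^2+s^n)=F_m+\Phi+O(\mathcal E).$$
Finally, differentiate $\int\psi Z_{il}=0$ in time. By (3.2) and (3.8),
$$\frac{\xi_{il}}{2c_*}=-\int_\Omega fv^pZ_{il}+O\big((W+s^{n-2})|\xi|\big).$$
The matrix (3.2) has a bounded inverse, so $|\xi|\le C\sqrt D$. Since $n-2\ge\frac{n-1}2$, the error is $O(\mathcal E)$. Now (3.8), (3.11) and (3.12) give (3.4). ∎

Written out, (3.4) reads
$$(\log\mu_i)'=-c_1\mu_i(M\mu)_i-c_2\delta_i^2+O(\mathcal E),\qquad a_i'=-c_3\delta_i^2\nabla_{a_i}(\mu\cdot M\mu)+O(\delta\mathcal E). \tag{3.13}$$
If $F\ge F_m$, then $\Phi\ge-C\mathcal E$ by (3.3). Recall that $c_2=0$ unless $k=\frac12$. Summing the first equation over $i$, we then obtain
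$$\Big(\sum_i\log\mu_i\Big)'=-\frac{c_1}{A^2}\Phi-\frac{c_2}2\sum_i\delta_i^2+O(\mathcal E)\le-\frac{c_2}2\sum_i\delta_i^2+C\mathcal E. \tag{3.14}$$

## 4. Proof of Theorem 1

The case $n\ge4$, $b>0$ is [JX1, Theorem 1.1]. In the other cases, Lemma 2.2 lets us assume that $\|v(t)\|_\infty\to\infty$.

**Step 1: times with comparable scales.** Let $t_j$ minimize $I$ on $[1,j]$. By Lemma 2.3,
$$I(t_j)\to0,\qquad t_j\to\infty,\qquad\|v(t_j)\|_\infty I(t_j)\le C.$$
Apply (F3) to this sequence. The Green representation gives $I(t_j)\ge c\int_{\{d\ge d_0/4\}}v(t_j)^p$. So $v_\infty=0$ by the strong maximum principle. Hence $m\ge1$, and $F\ge F_\infty=F_m$ at all times.

For large $j$, we have $v(t_j)\ge U_i/2$ on at least half of $B(a_i,\delta_i)$. Thus $\|v(t_j)\|_\infty\ge c/\mu_i$ and $I(t_j)\ge c\mu_i$ for every $i$. It follows that the scales are comparable, uniformly in $j$. By (F3), $s\to0$. After a small change, we may assume that the parameters at $t_j$ are adapted.

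**Step 2: trapping.** Define
$$\Psi=\frac1m\sum_i\log\mu_i-\min_i\log\mu_i,\qquad\text{so that}\qquad\Psi\le\log\frac{\max\mu_i}{\min\mu_i}\le m\Psi.$$
Choose $\Psi_0>\sup_j\Psi(t_j)$ with $\exp(\Psi_0)\inf G\ge2\sup|H|$, where the extrema are taken over $\{d\ge d_0\}^2$. Then choose $K>\max\{4/d_0,\exp(m(\Psi_0+1)/k)\}$, and take $\eta$ small.

Let $[t_j,T_j)$ be the maximal interval on which the adapted parameters continue and (3.1) holds. In this step, $o(1)$ refers to $j\to\infty$ and is uniform on this interval.

By Lemma 3.1, $\|v\|_\infty\le C\delta^{-k}$, so $\delta=o(1)$. Then $v(a_i,t)>C_0$, so $d(a_i)\ge d_0$ by (F2). By (F1), $\|f\|_\infty$, $D$ and $\int_{t_j}^\infty D$ are all $o(1)$. We now distinguish two kinds of times.

*Times when two centres are close.* If $r<1$, then $\Phi\le(Cr^{n-2}-c)s^{n-2}$. On the other hand, $\Phi\ge-C\mathcal E\ge-C(D+s^{n-1})$. So there is $r_0>0$ such that $s^{n-2}\le CD$ whenever $r<r_0$. Since $|\partial_{il}\Phi|\le Cs^{n-2}$, (3.4) gives $|\xi|\le CD$ at such times. Hence
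$$|\Psi'|+|(\log s)'|+|(\log r)'|\le CD\qquad\text{a.e. on }\{r<r_0\}. \tag{4.1}$$

*Times when $r\ge r_0$.* Here $s\le\delta/r_0=o(1)$ and $\mathcal E\le C(D+\delta^{n-1})$. Suppose that $\Psi>\Psi_0$, and let $\mu_i$ be a smallest component of $\mu$. By the choice of $\Psi_0$, we have $-\mu_i(M\mu)_i\ge c\delta^{n-2}$. Then (3.13) and (3.14) give
$$\Psi'\le-c\delta^{n-2}+C(D+\delta^{n-1})\le CD. \tag{4.2}$$

By (B), we conclude that $\Psi\le\Psi_0+o(1)$ and $s=o(1)$ on $[t_j,T_j)$. By (3.3), $\|v-\sum U_i\|_{p+1}=o(1)$. So for large $j$ every inequality in (3.1) holds with a margin, and therefore $T_j=\infty$.

**Step 3: conclusion.** Fix such a $j$. By (4.1) and (B), $r$ is bounded below on $[t_j,\infty)$. As $t\to\infty$, we have $\delta\to0$, $s\to0$ and $D\to0$. Now (3.3) and Lemma 3.1 give (ii). ∎

## 5. Proof of Theorem 2

### 5.1. Reduced equations

In this subsection we assume only that (3.13) holds, that $a$ stays in a compact subset of $\mathcal C_m$, and that the $\delta_i$ are small and comparable. Define
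$$z^{-k}=\frac1m\sum_i\frac{e_i(a)}{\mu_i},\qquad x_i=\frac{e_iz^k}{\mu_i},\qquad J=-\frac1m\sum_i\log x_i,$$
$$X=\frac{\rho(a)}z,\qquad Q=\alpha X+\beta(a).$$
Then $z\asymp\delta\asymp s$. The $x_i$ are bounded above and below and have mean $1$. Hence $J\asymp\sum(x_i-1)^2$.

From (3.13) and $Me=\rho e$ we get
$$|a'|\le Cz(z^{n-1}+D)\le C\mathcal E, \tag{5.1}$$
$$(\log z)'=-\alpha z^{n-1}X\sum_i\frac{e_i^2}{x_i}-\frac{c_2}{km}\sum_ix_i\delta_i^2+O(\mathcal E). \tag{5.2}$$

Suppose now that $X$ is bounded. By definition,
$$J=\frac1m\sum_i\log\frac{\mu_i}{e_i}-k\log z. \tag{5.3}$$
The spectral gap of $M$ gives $\mu\cdot M\mu\ge cJz^{n-2}-Cz^{n-1}$. Differentiating (5.3), we find
$$J'\le-cJz^{n-2}+C(z^{n-1}+D). \tag{5.4}$$
Put $\mathcal R=\sqrt J\,z^{n-1}+\mathcal E$. We have $\mu=z^k(e+O(\sqrt J))$ and $\nabla\rho=e\cdot(\nabla M)e$. So (3.13) gives $\alpha\rho'=-\gamma z^n+O(z\mathcal R)$. Together with (5.2), this yields
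$$(\log z)'=-z^{n-1}Q+O(\mathcal R),\qquad Q'=z^{n-1}(Q^2-\beta Q-\gamma)+O(\mathcal R). \tag{5.5}$$

We need one more observation, which does not require $X$ to be bounded. Suppose that $(\log z)'\le-\lambda z^{n-1}+g$ on $[t_1,t_2)$, where $\lambda>0$, $g\ge0$ and $\int(g+D)\le1$. Integrating this inequality, and then $z'\le-\lambda z^n+zg$ and (5.1), gives
$$z\le3z(t_1),\qquad\int_{t_1}^{t_2}(z^n+|a'|)\,dt\le C_\lambda z(t_1). \tag{5.6}$$

### 5.2. Classification

Take the parameters constructed in Section 4. We have $(\log|X|)'=\rho'/\rho-(\log z)'$. By (5.1) and (5.2), there is $X_1\ge1$ such that
$$X\ge X_1\ \Longrightarrow\ (\log X)'\ge-CD\ \text{ and }\ (\log z)'\le-z^{n-1}+CD,$$
$$X\le-X_1\ \Longrightarrow\ (\log|X|)'\le CD.$$
By (B), $X$ is bounded below.

**Case 1: $X$ is unbounded above.** Choose a late time $t_1$ at which $X(t_1)$ is very large. Then $X\ge X_1$ for all $t\ge t_1$. By (5.6), $a(t)$ converges to some $a^\infty$, and
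$$\rho(a^\infty)\ge(X(t_1)-C)z(t_1)>0.$$

Now (5.2) reads $(\log z)'=-\lambda(t)z^{n-2}+g$, with $\lambda\asymp1$ and $g\in L^1$. The function $\tilde z=z\exp\int_t^\infty g$ satisfies $(\tilde z^{2-n})'\asymp1$. Hence $z^{2-n}\asymp t$, and the numbers $\hat\nu_i=\mu_i\sqrt{2c_1t}$ are bounded above and below. By (3.13),
$$(\log\hat\nu_i)'=\frac1{2t}\big(1-\hat\nu_i(M(a^\infty)\hat\nu)_i+o(1)\big)+O(D).$$
The function $\Theta(\hat\nu)=\frac12\hat\nu\cdot M(a^\infty)\hat\nu-\sum\log\hat\nu_i$ is strictly convex and proper on $(0,\infty)^m$. Its unique critical point is $\nu$. Moreover,
$$\Theta'=-\frac1{2t}\Big(\sum_i\big(1-\hat\nu_i(M(a^\infty)\hat\nu)_i\big)^2+o(1)\Big)+O(D).$$
By (B), $\Theta\to\min\Theta$. Hence $\hat\nu\to\nu$, which is (a).

**Case 2: $X$ is bounded.** Then $\rho(a(t))\to0$. Since $z\to0$, (5.2) forces $\int z^{n-1}dt=\infty$. By (5.4) and (B), $J\to0$.

Let $\theta(t)=(t^{-1}+\int_t^\infty D)^{1/2}$. Then $\theta\to0$, and $D/\theta\le-2\theta'$ is integrable. Since $\sqrt{z^{n-1}D}\le\theta z^{n-1}+D/\theta$, we obtain
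$$\mathcal R\le o(z^{n-1})+g\qquad\text{with }g\in L^1. \tag{5.7}$$

*We claim that $Q(t)-Q_+(a(t))\to0$.* Use the time $\zeta$ defined by $d\zeta=z^{n-1}dt$, and let $\zeta_j\to\infty$. By (5.1), (5.5) and (5.7), along a subsequence we have $a(\zeta_j+\cdot)\to a^*$ and $Q(\zeta_j+\cdot)\to\bar Q$ locally uniformly. Here $a^*$ is constant, and $\bar Q$ is a bounded solution on $\mathbb R$ of
$$\bar Q_\zeta=\bar Q^2-\beta\bar Q-\gamma,$$
with $\beta,\gamma$ evaluated at $a^*$.

Integrate (3.14) over a translated $\zeta$-interval of fixed length. Using (5.3), (5.5) and $J\to0$, we find that the mean of $\bar Q$ over every interval is at least $\beta/2$. So $P=\bar Q-\beta/2$ is nonnegative and bounded. It solves $P_\zeta=P^2-P_0^2$, where $P_0=\sqrt{\beta^2/4+\gamma}$.

A solution starting above $P_0$ blows up. A solution starting in $[0,P_0)$ becomes negative. Hence $P\equiv P_0$, that is, $\bar Q\equiv Q_+(a^*)$. This proves the claim.

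Suppose that $a(t)$ has a limit point $a^*$ with $Q_+(a^*)>0$. This is automatic if $b>0$, since then $\beta>0$. At late times, (5.6) applies as long as $a$ stays in a fixed small neighbourhood of $a^*$. Since $z\to0$, it follows that $a(t)\to a^*$.

Otherwise $Q_+(a(t))\to0$. Then $b=0$, and all limit points of $a(t)$ lie in $\Sigma_m$.

In both cases $Q$ has a limit $Q_\infty$. Removing the integrable error as in Case 1, we obtain from (5.5) that
$$z^{1-n}=(n-1)(Q_\infty+o(1))\,t.$$
Since $\delta_i=e_i^{1/k}z(1+o(1))$, this gives (b) or (c).

### 5.3. When $\Sigma_m$ is empty

Let $b=0$ and $\mathcal G=\sum e_iG(\cdot,a_i)$. By Hopf's lemma, $\nabla\mathcal G\ne0$ on $\partial\Omega$.

Suppose that $\Omega$ is star-shaped about $0$ and that $a\in\Sigma_m$. The equations $Me=0$ and $\nabla\rho=0$ say exactly that $\mathcal G=e_i\Gamma(x-a_i)+O(|x-a_i|^2)$ near each $a_i$. Consider the Pohozaev field
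$$(x\cdot\nabla\mathcal G+k\mathcal G)\nabla\mathcal G-\tfrac12|\nabla\mathcal G|^2x,$$
which is divergence free away from the poles. The same field built from $e_i\Gamma(x-a_i)$ has zero flux around $a_i$, as one sees on large spheres. The remainder changes the flux through $\partial B(a_i,\varrho)$ by $O(\varrho)$. Hence $\int_{\partial\Omega}(x\cdot\mathbf n)|\nabla\mathcal G|^2=0$, a contradiction.

For the parallel domains, Hadamard's formula gives $\partial_h\rho=-\int_{\partial\Omega_h}|\nabla\mathcal G|^2<0$. So $\{(h,a):\rho=0\}$ is a smooth hypersurface. By Sard's theorem, almost every $h$ is a regular value of its projection to the $h$-axis, for all $m$ simultaneously. For such $h$, every $\Sigma_m$ is empty. ∎

## 6. Proof of Theorem 3

We use topological shooting, as in [CMM]. We first treat the case $\rho(a^0)=0$, $\nabla\rho(a^0)\ne0$. Put $Q_*=Q_+(a^0)>0$.

Fix $K$ so that the first two conditions in (3.1) hold with a margin when $a$ is near $a^0$ and $J$ is small. Then fix $\eta$. We choose three more small numbers in this order: $\theta$, then $\omega$, then $\varepsilon$. Constants are independent of all three, and $o(1)$ refers to $\varepsilon\to0$.

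Fix cutoffs $\phi_i\in C_c^\infty(\Omega;[0,1])$ with disjoint supports, equal to $1$ near $a_i^0$. Define
$$y_i=\int(\phi_iv)^{p+1}-V,\qquad\Xi=(\Xi_0,\dots,\Xi_m)=\Big(\frac{4(Q-Q_*)}{Q_*},\frac{y_1}\omega,\dots,\frac{y_m}\omega\Big).$$

**Step 1: initial data.** For $\pi=(\pi_0,\dots,\pi_m)\in[-2,2]^{m+1}$, define $X_0$ and $l_i>0$ by
$$\alpha X_0+\beta(a^0)=Q_*(1+\pi_0/4),\qquad l_i^{p(p+1)}V=V+\omega\pi_i.$$
Take
$$a=a^0+\varepsilon X_0\frac{\nabla\rho(a^0)}{|\nabla\rho(a^0)|^2},\qquad\delta_i=\varepsilon\,e_i(a^0)^{1/k},\qquad\sigma=\sum_il_iPU_i,\qquad v_0=\mathbf G(\sigma^p).$$
For every $\theta'>0$, we have $|\sigma^p-\sum l_i^pU_i^p|\le\theta'\sum U_i^p+C_{\theta'}\varepsilon^{kp}$. Also $\mathbf G1\le C\varepsilon^{-k}\sigma$. Hence $v_0=(1+o(1))\sum l_i^pPU_i$ uniformly in $\Omega$. It follows that, at $t=0$,
$$\|f\|_\infty+\Big\|v_0-\sum U_i\Big\|_{p+1}\le C\omega,\qquad\int\psi Z_{il}=o(1),$$
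$$F(v_0)=V\sum_i\Big(l_i^{2p}-\tfrac{n-2}nl_i^{p(p+1)}\Big)+o(1)\le F_m+o(1).$$
After adapting the parameters, we have $z=\varepsilon(1+o(1))$, $J=o(1)$ and $\Xi=\pi+o(1)$.

Let $u$ solve (1.1) with $u(0)=v_0$. Put $v=(1-q\tau)^{-k/2}u$, where $1-q\tau=\exp(-qt)$. Then $v$ solves (1.2). If (3.1) holds for all $t$, then $T^*=1/q$ and $v$ is the rescaled solution of $u$.

We control $f$ for $t\le1$ by the scaling argument of [BC]. We have $R_-v_0^p\le Lv_0\le R_+v_0^p$, with constants $R_\pm=1+O(\omega)$. Let $\lambda_\pm(h)=(1-qR_\pm h)^{k/2}$. Comparison gives $\lambda_+(h)v_0\le u(h)\le\lambda_-(h)v_0$. A second comparison gives
$$\lambda_+u(\lambda_+^{1-p}\tau)\le u(\tau+h)\le\lambda_-u(\lambda_-^{1-p}\tau).$$
Differentiating at $h=0$, we get
$$\frac{R_-}{1-qR_-\tau}\le\frac{Lu}{u^p}\le\frac{R_+}{1-qR_+\tau}.$$
Thus $\|f\|_\infty\le C\omega$ for $t\le1$. By elliptic estimates, $v$ is continuous in $H_0^1$ at $t=0$.

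**Step 2: bootstrap.** Let $[0,T_0)$ be the maximal interval on which (3.1) holds with adapted parameters and
$$|a-a^0|<\theta,\qquad z<4\varepsilon,\qquad J<\theta^2,\qquad|\Xi|_\infty<3.$$
We show that only the last condition can fail at $T_0$.

By Lemma 3.1, $\|v\|_2=o(1)$, and $v=o(1)$ outside the sets $\{\phi_i=1\}$. Let $E_i=\int(f+\frac2n)(\phi_iv)^{p+1}$, so that $F=\sum E_i+o(1)$. Test $Lv=(1+f)v^p$ with $\phi_i^2v$, and use the sharp Sobolev inequality, whose constant is $V^{2/n}$. This gives
$$\begin{aligned}E_i&=\int|\nabla(\phi_iv)|^2-\tfrac{n-2}n(V+y_i)+o(1)\\&\ge V^{2/n}(V+y_i)^{\frac{n-2}n}-\tfrac{n-2}n(V+y_i)+o(1)\ \ge\ \tfrac2nV-C\omega^2.\end{aligned}$$
Since $F\le F_m+o(1)$, we obtain
$$\big|E_i-\tfrac2nV\big|+\int_0^{T_0}D\,dt\le C\omega^2. \tag{6.1}$$
Consequently,
$$y_i'=-\tfrac{p+1}p\big(E_i-\tfrac2n(V+y_i)\big)=qy_i+O(\omega^2). \tag{6.2}$$

Next we bound $f$. In the metric $\mathfrak g=v^{p-1}dx^2$,
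$$\partial_tf=\tfrac1p\Delta_{\mathfrak g}f+q(1+f)f,\qquad\partial_t\,d\mathrm{vol}_{\mathfrak g}=-\tfrac{p+1}pf\,d\mathrm{vol}_{\mathfrak g}.$$
Integration by parts produces no boundary terms. The Sobolev inequality
$$\|\phi\|_{L^{p+1}(\mathfrak g)}^2\le C\int\big(|\nabla\phi|_{\mathfrak g}^2+(1+f)\phi^2\big)\,d\mathrm{vol}_{\mathfrak g}$$
holds with $C=C(n,b,\Omega)$. These facts are [JX1, Lemmas 2.2 and 2.3]. Since $|f|<\frac12$, Moser's iteration for this linear equation gives $\|f(t)\|_\infty^2\le C\int_{t-1/2}^tD$ for $t\ge1$. Together with Step 1 and (6.1), we get $\|f\|_\infty\le C\omega$ on $[0,T_0)$. Then (3.3) gives $\|v-\sum U_i\|_{p+1}^{p+1}\le C\omega^2$.

By (5.4) and (B), $J\le\theta^2/2+C\omega^2$. Also $\mathcal R\le C\theta z^{n-1}+CD/\theta$ and $Q>Q_*/4$. So (5.5) gives
$$(\log z)'\le-\tfrac18Q_*z^{n-1}+CD/\theta. \tag{6.3}$$
By (5.6), $z\le3z(0)$ and $|a-a^0|\le C\varepsilon$. Thus every condition except $|\Xi|_\infty<3$ holds with a margin.

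**Step 3: shooting.** By (5.5),
$$\Xi_0'=z^{n-1}\big((Q-Q_-(a^0))\,\Xi_0+O(\theta)\big)+O(D/\theta),\qquad Q-Q_-(a^0)\ge Q_*/4.$$
So there is $C_1$ such that $|\Xi_0|'>-C_1D/\theta$ whenever $|\Xi_0|\ge\frac14$. Define
$$\mathcal N(t)=\max\Big\{|\Xi_0|+\frac{C_1}\theta\int_0^tD,\ |\Xi_1|,\dots,|\Xi_m|\Big\}.$$
By (6.1), the integral term is at most $\frac14$. Using also (6.2), we see that each entry of the maximum is strictly increasing whenever it is at least $\frac12$.

Suppose that for every $\pi$ there is a first time $T(\pi)\in[0,T_0)$ at which $\mathcal N\ge1$. The data $v_0$ depend continuously on $\pi$ in relative error. By comparison with scaled solutions, $v$ depends continuously on $\pi$, uniformly on compact time intervals. The same then holds for the adapted parameters, for $F$ (by elliptic estimates), and for $\int_0^tD=\frac p2(F(0)-F(t))$.

By strict monotonicity, $T(\pi)$ is therefore continuous. The map $\pi\mapsto\Xi(T(\pi))$ is continuous and has no zero. On the boundary of the cube, $T=0$ and this map equals $\pi+o(1)$. This contradicts Brouwer's theorem.

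Hence, for some $\pi$, we have $\mathcal N<1$ throughout $[0,T_0)$. By Step 2, $T_0=\infty$. By (6.3) and (5.6), $z\to0$, so $F_\infty=F_m$ and Section 5 applies. Since $X$ is bounded and $a$ stays within $C\varepsilon$ of $a^0$, the solution is of type (b).

**The case $\rho(a^0)>0$.** Omit $\pi_0$, $\Xi_0$ and $J$, and start from $a=a^0$ and $\delta_i=\varepsilon$. Choose $\Psi_0>0$ and $K$ as in Section 4, with the extrema of $G$ and $H$ taken near the points $a_i^0$. Replace the condition on $J$ by $\Psi<\Psi_0+1$.

The estimates (6.1), (6.2) and $\|f\|_\infty\le C\omega$ are unchanged. Since $M$ is positive definite near $a^0$, we have $\Phi\ge0$. So (3.14) and (4.2) hold, and $\Psi\le\Psi_0+C\omega^2$.

Since $X\ge c/\varepsilon$, (5.2) gives $(\log z)'\le-z^{n-1}+CD$, which replaces (6.3). Step 3 with $\mathcal N=\max_i|y_i|/\omega$ now produces a solution with $z\to0$ and $|a-a^0|\le C\varepsilon$. It is of type (a). ∎
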